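# Serre duality on flag manifolds and second adjointness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beilinson, Bezrukavnikov and Mirković proved that the Serre functor on Schubert-constructible sheaves on a complex flag variety is the square of the long Radon transform. We prove a duality theorem for sheaves on any real or complex flag manifold, over any coefficient field, which contains their formula. It shows that for every reductive subgroup with finitely many orbits, the Serre functor is a *single* Radon transform composed with a Cartan involution. As an application we prove the second adjointness conjecture of Chen, Gaitsgory and Yom Din for bounded constructible complexes on the flag variety, with arbitrary twist.

## 1. Introduction

### 1.1. Previous results

A *Serre functor* is an autoequivalence $S$ with natural isomorphisms $\operatorname{Hom}(E,SF)\cong\operatorname{Hom}(F,E)^*$.

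Let $X$ be the flag variety of a complex reductive group, and put $d=\dim_{\mathbb C}X$. Let $R=\mathrm{pr}_{2*}\mathrm{pr}_1^*[d]$ be the Radon transform along the open orbit in $X\times X$. The main theorem of [BBM, §2.5], conjectured by Kapranov, says that the full twist $R^2$ is the Serre functor on Schubert-constructible complexes.

Mazorchuk and Stroppel [MS] extended this to singular and parabolic blocks of category $\mathcal O$. Absolute and relative versions for Hecke categories were proved in type A by Gorsky, Hogancamp, Mellit and Nakagane [GHMN], for Weyl groups by Ho and Li [HL], and for all finite Coxeter groups by Sandvik [Sa]. All these results concern Bruhat stratifications or their algebraic models.

For other orbit stratifications, the best results I know are the following, both for D-modules.

* Gaitsgory and Yom Din [GY] showed that for a group acting with finitely many orbits, the Serre functor of the equivariant category is inverse to Drinfeld's pseudo-identity functor. For Harish-Chandra modules they expressed it as the composite of the contragredient and cohomological dualities. Neither description identifies it with a Radon transform.
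* Chen, Gaitsgory and Yom Din [CGY] computed the pseudo-identity functor through two long intertwining functors for the group $MN$ of §1.3 below. They also posed the *second adjointness conjecture* [CGY, Conjectures 0.4.2 and 4.4.5], an archimedean analogue of Bernstein's theorem. In [GY] it is shown to be equivalent to a compatibility of the Serre functor with induction. To my knowledge it has remained open.

### 1.2. The duality theorem

Let $G\subset GL_m(\mathbb R)$ be the group of real points of a connected reductive group, embedded so that it is stable under transposition. Put
$$\sigma(g)=(g^t)^{-1},\qquad C=G^\sigma,\qquad \mathfrak s=\{a\in\mathfrak g: a^t=a\},\qquad \langle\xi,\eta\rangle=\operatorname{tr}(\xi\eta).$$
Complex groups are included by restriction of scalars. For them, $\sigma$ is conjugation with respect to the compact form $C$.

For $\tau\in\mathfrak s$, decompose $\mathfrak g=\mathfrak g_\tau^-\oplus\mathfrak g^0_\tau\oplus\mathfrak g^+_\tau$ by the signs of the eigenvalues of $\operatorname{ad}\tau$. Let $P_\tau=L_\tau N_\tau$ be the parabolic subgroup with Lie algebra $\mathfrak g^0_\tau\oplus\mathfrak g^+_\tau$. Every parabolic subgroup has this form.

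Fix $P=P_\nu$, and let $X=G/P$ with base point $o$. Put
$$U=\{(go,\sigma(g)o):g\in G\}\subset X\times X .$$
This is an open neighbourhood of the diagonal. Let $p_1,p_2:U\to X$ be the projections.

Fix any field $k$. Let $D(X)$ be the bounded derived category of semialgebraically constructible sheaves of $k$-vector spaces. Define
$$\Phi=p_{2*}\,p_1^!:D(X)\to D(X).$$
Restriction from $U$ to the diagonal gives a natural map, constructed in §2,
$$r:\operatorname{RHom}(E,\Phi F)\to\operatorname{RHom}(F,E)^* .$$
Let $\mu:T^*X\to\mathfrak g$ be the moment map. Write $\mathcal V(F)=\mu(\operatorname{SS}F)$ for the image of the microsupport of $F$.

**Theorem A.** *Let $E,F\in D(X)$. Suppose that for all $\xi\in\mathcal V(F)$ and $\eta\in\mathcal V(E)$ there is $\tau\in\mathfrak s$, orthogonal to $\xi$ and $\eta$, such that $\xi\in\mathfrak g^+_\tau$ or $\eta\in\mathfrak g^+_\tau$. Then $r$ is an isomorphism.*

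For an algebraic subgroup $H\subset G$, let $D_{(H)}(X)\subset D(X)$ be the full subcategory of complexes whose cohomology sheaves are locally constant on $H$-orbits. Arbitrary monodromy is allowed. For unipotent $N$, let $\mathrm{Av}^N_*$ be the right adjoint of the inclusion $D_{(N)}(X)\subset D(X)$. Let $\omega_X$ be the dualizing complex.

**Theorem B.** *Let $\tau\in\mathfrak s$, and let $H_0\subset L_\tau$ be a $\sigma$-stable algebraic subgroup. Suppose that $H=H_0N_\tau$ has finitely many orbits on $X$. Then $D_{(H)}(X)$ has Serre functor*
$$S\cong\mathrm{Av}_*^{N_\tau}\circ\Phi .$$
*In the two extreme cases this becomes:*

*(a) If $H$ is $\sigma$-stable and has finitely many orbits, then $S\cong\Phi$.*

*(b) If $H$ is parabolic, then $S\cong\Phi(\omega_X^{-1}\otimes\Phi(-))$.*

Every reductive algebraic subgroup is conjugate to a $\sigma$-stable one [Mo]. So (a) covers all reductive subgroups with finitely many orbits. Examples are symmetric subgroups, all reductive spherical subgroups, and real forms acting on complex flag varieties.

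Suppose $X$ is the variety of Borel subalgebras of a complex group. Then $\sigma$ acts on $X$, and $U$ is the set of $(x,y)$ with $x$ opposite to $\sigma y$. Hence $\Phi=\sigma^*R[d]$, and $\sigma^*$ is an involution commuting with $R$. Part (b) then gives $S\cong R^2$, which is the formula of [BBM]. Part (a) gives
$$S\cong\sigma^*R[d],\qquad S^2\cong R^2[2d].$$
So for reductive $H$, the full twist is, up to shift, the *square* of the Serre functor.

### 1.3. Second adjointness

Now let $G$ be complex and let $X$ be its full flag variety. Let $\theta$ be an algebraic involution of $G$ and put $K=G^\theta$. Let $Q$ be a parabolic subgroup, minimal subject to $\theta Q$ being opposite to $Q$. Let $N$ and $N^-$ be the unipotent radicals of $Q$ and $\theta Q$. Put
$$M=K\cap Q,\qquad \ell=\dim_{\mathbb C}K/M,\qquad \varepsilon=\det(\mathfrak k/\mathfrak m):M\to\{\pm1\}.$$

Fix an arbitrary twist (see §6), and let $D_H$ denote the twisted bounded constructible $H$-equivariant derived category of $X$. Let $I_!$ and $I_*$ be the left and right adjoints of the forgetful functor $D_K\to D_M$. Let $\mathrm{Av}^N_!$ and $\mathrm{Av}^N_*$ be those of $D_{MN}\to D_M$, and similarly for $N^-$. We omit forgetful functors from the notation. By [CGY], the Casselman–Jacquet functor is
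$$J=\mathrm{Av}_!^N\circ\mathrm{Av}_*^{N^-}:D_K\to D_{MN}.$$

**Theorem C.** *For $F\in D_{MN}$ there is a natural isomorphism*
$$I_!\,\mathrm{Av}_*^{N^-}F\;\cong\;I_*(F\otimes\varepsilon)[\ell].$$
*The principal series functor $I_*:D_{MN}\to D_K$ is left adjoint to $J(-)\otimes\varepsilon[\ell]$.*

For $k=\mathbb C$, the Riemann–Hilbert correspondence turns this into the conjecture of [CGY] for bounded coherent complexes of $\mathcal D_\lambda$-modules, for every $\lambda$. (Our $N$ is their $N^-$.) By localization it gives the corresponding statement for $(\mathfrak g,K)$-modules with regular central character.

### 1.4. Scope and sources

The new results are Theorems A and C, and Theorem B outside the cases recalled in §1.1, in particular B(a) and the case of real flag manifolds. We work with triangulated categories in the classical topology. We do not treat étale sheaves in positive characteristic or non-crystallographic Coxeter groups. Nor do we treat the versions of second adjointness for unbounded DG categories or for $\mathfrak g$-modules with singular central character.

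The proof of Theorem A combines microlocal Morse theory [KS] with the convexity argument of Kempf and Ness [KN]. Kuo and Li [KL] also study Serre functors microlocally, through wrapping. The use of the compact form was suggested by [MUV] and by the invariant Hermitian forms of [SV].

## 2. Preliminaries

### Geometry

The group $C$ acts transitively on $X$. For $x\in X$, let $\mathfrak p_x$ be its stabilizer in $\mathfrak g$, and let $\mathfrak n_x=\mathfrak p_x^\perp$. The elements of $\mathfrak n_x$ are nilpotent matrices. The moment map is defined by
$$\langle\mu(\alpha),\zeta\rangle=\alpha(\zeta\cdot x)\qquad(\alpha\in T^*_xX,\ \zeta\in\mathfrak g).$$
It maps $T_x^*X$ isomorphically onto $\mathfrak n_x$.

Let $G$ act on $U$ by $g(x,y)=(gx,\sigma(g)y)$. Then $U=G/L$ with $L=P\cap\sigma P=L_\nu$. Since $\dim G/L=2\dim X$, the set $U$ is open. It is stable under exchange of the factors. It contains the diagonal, which is the $C$-orbit of $(o,o)$. Its fibres $U_y=\{x:(x,y)\in U\}$ are open Schubert cells:
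$$U_o=N_{-\nu}\,o,\qquad U_{gy}=\sigma(g)U_y. \tag{1}$$

### Sheaves

All functors are derived, and $\mathbb D$ is Verdier duality. We use the following facts about constructible complexes from [KS].

**(S1)** On a product, $\mathcal Hom(\mathrm{pr}_2^*E,\mathrm{pr}_1^!F)\cong F\boxtimes\mathbb DE$. The microsupport of this complex lies in $\operatorname{SS}F\times(-\operatorname{SS}E)$. Also $\mathbb D\,\mathcal Hom(F,E)\cong F\otimes\mathbb DE$. [3.4.4, 3.4.6, 5.4.2]

**(S2)** For a submersion $f$, the set $\operatorname{SS}(f^*F)$ consists of the pullbacks of covectors in $\operatorname{SS}F$. A complex on the source has cohomology locally constant on the fibres of $f$ if and only if its microsupport annihilates the tangent spaces to the fibres. [5.4.5]

**(S3)** For a bundle $f$ with Euclidean fibres, $F\cong f_*f^*F$. Every complex whose cohomology is locally constant on the fibres is a pullback. [2.7.8]

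**(S4)** If $\rho:Y\to\mathbb R$ is smooth and proper and $(t,c\,dt)\in\operatorname{SS}(\rho_*F)$, then $c\,d\rho_y\in\operatorname{SS}F$ for some $y\in\rho^{-1}(t)$. [5.4.4]

**(S5)** If $\operatorname{SS}E\cap\operatorname{SS}F$ lies in the zero section, then $\mathcal Hom(E,k_X)\otimes F\to\mathcal Hom(E,F)$ is an isomorphism. [5.4.14]

**(S6)** Let $\mathbb R$ act linearly and diagonalizably on a real vector space $V$, with negative weights. If the cohomology of $F$ is locally constant on flow lines, then $R\Gamma(V,F)\cong F_0$. [3.7.5; raising coordinates to suitable signed powers makes the action scalar.]

Since $X$ is compact, (S1) gives
$$\operatorname{RHom}(E,\Phi F)=R\Gamma(U,F\boxtimes\mathbb DE),\qquad \operatorname{RHom}(F,E)^*=R\Gamma(X,F\otimes\mathbb DE). \tag{2}$$
We define $r$ to be restriction from $U$ to the diagonal.

The second identity and the map in (S5) give another natural map,
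$$b:\operatorname{RHom}(F,E)^*\to\operatorname{RHom}(E,F\otimes\omega_X). \tag{3}$$
By (S5), *$b$ is an isomorphism if $\mathcal V(E)\cap\mathcal V(F)\subset\{0\}$.*

## 3. Proof of Theorem A

**Lemma 1.** *Let $n$ be a real square matrix, let $a=n+n^t$, and let $\tau$ be symmetric. Suppose that $e^ane^{-a}$ lies in the sum of the positive eigenspaces of $\operatorname{ad}\tau$. Then $\operatorname{tr}(a\tau)\ge0$, with equality only if $n=0$.*

*Proof.* For a subspace $W\ne0$, let $\pi_W$ be the orthogonal projection onto $W$. Let $w$ span the top exterior power of $W$, and put $\varphi_W(t)=\log\|e^{ta}w\|$. Differentiating in an orthonormal basis of $e^{ta}W$ gives
$$\varphi_W'(t)=\operatorname{tr}(a\,\pi_{e^{ta}W}).$$
The matrix $a$ acts symmetrically on exterior powers. Hence $\varphi_W(t)=\frac12\log\sum_j\beta_je^{2\lambda_jt}$, with all $\beta_j>0$ and the $\lambda_j$ distinct. If the sum has more than one term, $\varphi_W$ is strictly convex. Otherwise $w$ is an eigenvector, so $aW\subset W$ and $\varphi_W$ is affine.

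Let $c_1>\dots>c_s$ be the eigenvalues of $\tau$. Let $V_i$ be the sum of the eigenspaces for $c_1,\dots,c_i$, and put $W_i=e^{-a}V_i$. By hypothesis $e^ane^{-a}$ maps $V_i$ into $V_{i-1}$. Thus $n$ is nilpotent and preserves each $W_i$, and
$$\varphi'_{W_i}(0)=\operatorname{tr}(a\pi_{W_i})=2\operatorname{tr}(n|_{W_i})=0 .$$
The case $i=s$ gives $\operatorname{tr}a=0$. By convexity,
$$\operatorname{tr}(a\pi_{V_i})=\varphi'_{W_i}(1)\ge0,$$
with equality only if $a$ preserves $W_i$, in which case $W_i=V_i$.

Since $\tau=c_s\cdot1+\sum_{i<s}(c_i-c_{i+1})\pi_{V_i}$, we obtain
$$\operatorname{tr}(a\tau)=\sum_{i<s}(c_i-c_{i+1})\operatorname{tr}(a\pi_{V_i})\ge0 .$$

Suppose equality holds. Then the symmetric matrix $a$ preserves every $V_i$, so it is block diagonal for the eigenspaces of $\tau$. Also $W_i=V_i$ for all $i$, so $n$ is strictly block upper triangular. Now $a=n+n^t$ forces $n=0$. ∎

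*Proof of Theorem A.* **Step 1: an exhaustion function.** Put $Y=G/(C\cap P)$, and note that $C\cap P=C\cap L$. The Cartan decomposition $G=\exp(\mathfrak s)C$ identifies $Y$ with $\mathfrak s\times X$. The projection $q:Y\to G/L=U$ becomes
$$q(a,x)=(e^ax,\;e^{-a}x).$$
It is a $G$-equivariant bundle with Euclidean fibre $L/(C\cap L)\cong\mathfrak g^0_\nu\cap\mathfrak s$.

The function $\rho(a,x)=\frac12\operatorname{tr}(a^2)$ is proper, and $q$ identifies $\rho^{-1}(0)$ with the diagonal. Put $\mathcal F=q^*\big((F\boxtimes\mathbb DE)|_U\big)$. By (2), (S3) and proper base change, $r$ is the restriction map
$$R\Gamma(\mathbb R,\rho_*\mathcal F)\to(\rho_*\mathcal F)_0. \tag{4}$$

We need the derivative of $\rho$ along the action of $\zeta\in\mathfrak g$. As a function on $G$, we have $\rho(g)=\frac18\operatorname{tr}\big((\log gg^t)^2\big)$. At the point $(a,x)$ the matrix $gg^t$ equals $e^{2a}$, and its derivative along $\zeta$ is $\zeta e^{2a}+e^{2a}\zeta^t$. Therefore
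$$d\rho\big(\zeta\cdot(a,x)\big)=\tfrac12\operatorname{tr}\big(ae^{-2a}(\zeta e^{2a}+e^{2a}\zeta^t)\big)=\langle a,\zeta\rangle. \tag{5}$$

**Step 2: if $\pm d\rho\in\operatorname{SS}\mathcal F$ at $(a,x)$, then $a=0$.** By (S1) and (S2), $d\rho$ is the pullback of a covector on $X\times X$ whose two components have moments
$$\xi\in\pm\mathcal V(F)\cap\mathfrak n_{e^ax},\qquad \eta\in\pm\mathcal V(E)\cap\mathfrak n_{e^{-a}x}.$$
By equivariance of $q$, this pullback takes the value $\langle\xi,\zeta\rangle+\langle\eta,-\zeta^t\rangle$ on $\zeta\cdot(a,x)$. Comparison with (5) gives
$$a=\xi-\eta^t. \tag{6}$$

Put $n=e^{-a}\xi e^a$ and $n'=-e^a\eta e^{-a}$. Both lie in $\mathfrak n_x$. Conjugating (6) by $e^{-a}$ gives $a=n+(n')^t$. Since $a$ is symmetric, so is $n-n'$. This matrix is also nilpotent, so $n=n'$. Thus
$$a=n+n^t,\qquad \xi=e^ane^{-a},\qquad \eta=e^{-a}(-n)e^{a}.$$

The hypothesis of the theorem is insensitive to the signs of $\xi$ and $\eta$, so it supplies an element $\tau$. By (6), $\operatorname{tr}(a\tau)=0$. If $\xi\in\mathfrak g^+_\tau$, apply Lemma 1 to $n$. If $\eta\in\mathfrak g_\tau^+$, apply it to $-n$. In either case $n=0$, so $a=0$.

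**Step 3: conclusion.** The complex $\rho_*\mathcal F$ is supported on $[0,\infty)$. By Step 2, (S4) and (S2), its cohomology is locally constant on $(0,\infty)$. The extension by zero of a constant sheaf from $(0,\infty)$ to $[0,\infty)$ has no cohomology. Hence (4) is an isomorphism. ∎

Some hypothesis is needed. If $(x,y)\in U$ and $x\neq y$, take the skyscrapers $F=k_x$ and $E=k_y$. Then the source of $r$ is $k$ and its target is $0$.

## 4. Properties of $\Phi$

The left adjoint of $\Phi$ is $\Psi=p_{1!}p_2^*$. Since $U$ is symmetric, $\Psi\cong\mathbb D\Phi\mathbb D$. The next lemma is well known for complex groups; see [BB] and [Ya]. We give a proof that includes real groups.

**Lemma 2.** *$\Phi$ is an equivalence, with inverse $\Psi$.*

*Proof.* Let $k_{U_x}$ be the constant sheaf on $U_x$ extended by zero. We claim that
$$R\Gamma(U_{x'},k_{U_x})=\begin{cases}k&\text{if }x=x',\\0&\text{if }x\ne x'.\end{cases} \tag{7}$$
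Choose a maximal abelian subspace $\mathfrak a\subset\mathfrak s$ containing $\nu$. By (1) and the Bruhat decomposition, we may assume $x'=o$ and $x=wo$, where $w\in C$ normalizes $\mathfrak a$.

The flow $e^{t\nu}$ preserves both cells, and it acts on $U_o\cong\mathfrak g_\nu^-$ linearly with negative weights. By (S6), the left side of (7) is the stalk of $k_{U_{wo}}$ at $o$. Now $o\in U_{wo}=wU_o$ if and only if $w^{-1}o\in U_o$. The point $w^{-1}o$ is fixed by the flow, and $o$ is the only fixed point in $U_o$. This proves (7).

Let $j:U\to X\times X$ be the inclusion. By homogeneity, the pair $(X\times X,U)$ is locally trivial over the first factor. The Künneth formula therefore gives
$$\Phi F\cong\mathrm{pr}_{2!}\big(j_*p_1^!k_X\otimes\mathrm{pr}_1^*F\big).$$
The functor $\Psi$ is likewise given by the kernel $k_U$. So $\Psi\Phi$ is given by the convolution $\mathcal K$ of these two $C$-equivariant kernels.

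Since $\Phi k_x=\mathbb Dk_{U_x}$, the stalks of $\mathcal K$ are
$$\mathcal K_{(x,x')}=(\Psi\Phi k_x)_{x'}=R\Gamma_c(U_{x'},\mathbb Dk_{U_x})=R\Gamma(U_{x'},k_{U_x})^* .$$
By (7) and $C$-equivariance, $\mathcal K$ is a rank one local system on the diagonal. Hence $\Psi\Phi$ is an equivalence, and so is $\Phi\Psi\cong\mathbb D\Psi\Phi\mathbb D$. Therefore $\Phi$ is an equivalence, and its adjoint is its inverse. ∎

**Lemma 3.** *Let $H\subset G$ be an algebraic subgroup.*

1. *$F\in D_{(H)}(X)$ if and only if $\mathcal V(F)\subset\mathfrak h^\perp$.*
2. *$\Phi$ restricts to an equivalence $D_{(H)}(X)\to D_{(\sigma H)}(X)$.*
3. *If $H$ normalizes a unipotent subgroup $N$, then $\mathrm{Av}_*^N$ preserves $D_{(H)}(X)$.*

*Proof.* For (1), pull $F$ back by the action map $H\times X\to X$. Then apply (S2) to the action map and to the projection onto $X$.

Given a flow $\mathrm{act}:\mathbb R\times Z\to Z$, call a complex $F$ on $Z$ *invariant* if $\mathrm{act}^*F\cong\mathrm{pr}^*F$. By smooth base change, invariance is preserved by $f^*$, $f^!$, $f_*$ and $f_!$ when $f$ commutes with the flows. By (S2) and (S3), $F\in D(X)$ is invariant under $e^{t\zeta}$ if and only if $\mathcal V(F)\perp\zeta$.

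The flow of $\zeta$ on $U$ covers the flow of $\zeta$ under $p_1$, and the flow of $\sigma\zeta$ under $p_2$. So $\Phi$ maps $D_{(H)}(X)$ into $D_{(\sigma H)}(X)$, and $\Psi$ maps back. This proves (2).

Since $N$ is contractible, $\mathrm{Av}_*^N=\mathrm{act}_*\mathrm{pr}^*$ for the two maps $N\times X\to X$ [BL, §3.7]. Both maps are $H$-equivariant for the action $h(u,x)=(huh^{-1},hx)$. This proves (3). ∎

## 5. Proof of Theorem B

We use the real Hilbert–Mumford criterion in the following form.

> Let $H_0\subset G$ be a $\sigma$-stable algebraic subgroup, and let $v$ be a vector in a real algebraic representation of $H_0$. Suppose all homogeneous invariant polynomials of positive degree vanish at $v$. Then $v$ lies in the sum of the positive eigenspaces of some $\tau_1\in\mathfrak h_0\cap\mathfrak s$.

Indeed, [Bi, Theorem 5.2] or [Ke, Corollary 4.3] provides a destabilizing cocharacter defined over $\mathbb R$. Conjugation by an element of its own parabolic subgroup of $H_0$ moves its generator into $\mathfrak h_0\cap\mathfrak s$. Such a conjugation does not change the sum of the positive eigenspaces.

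For complex reductive $H$, a statement close to the next lemma appears in [Pe].

**Lemma 4.** *Let $H=H_0N_\tau$ be as in Theorem B, and let $\xi\in\mathfrak h^\perp\cap\mathfrak n_x$ for some $x\in X$. Then $\xi\perp\tau$, and $\xi\in\mathfrak g^+_{\tau'}$ for some $\tau'\in(\mathfrak h_0\cap\mathfrak s)+\mathbb R\tau$.*

*Proof.* We have $\mathfrak h^\perp\subset(\mathfrak g_\tau^+)^\perp=\mathfrak g_\tau^0\oplus\mathfrak g_\tau^+$. Write $\eta_0$ for the $\mathfrak g^0_\tau$-component of $\eta\in\mathfrak g$.

Let $f_0$ be a homogeneous $H_0$-invariant polynomial of positive degree on $\mathfrak g_\tau^0$, and put $f(\eta)=f_0(\eta_0)$. The restriction of $f$ to $\mathfrak h^\perp$ is $H$-invariant. We claim that $f(\xi)=0$.

Let $\nabla f$ be the gradient with respect to $\langle\,,\rangle$. For $\eta\in\mathfrak h^\perp$ and $\zeta\in\mathfrak h$, invariance gives $\langle\nabla f(\eta),[\zeta,\eta]\rangle=0$. Thus $[\nabla f(\eta),\eta]\in\mathfrak h^\perp$. So the vector field
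$$(y,\eta)\longmapsto\big(\nabla f(\eta)\cdot y,\ [\nabla f(\eta),\eta]\big)$$
on $X\times\mathfrak g$ is tangent to $X\times\mathfrak h^\perp$. It is tangent to $G$-orbits, and hence to the $G$-stable submanifold $\{(y,\eta):\eta\in\mathfrak n_y\}$. Its integral curve $(x_t,\xi_t)$ through $(x,\xi)$ therefore satisfies
$$\xi_t\perp\mathfrak h+\mathfrak p_{x_t}.$$

The $H$-orbits are finitely many locally closed submanifolds. So for a dense open set of times $t$, the curve $x_t$ lies locally in one orbit. At such times its velocity is tangent to that orbit, which means $\nabla f(\xi_t)\in\mathfrak h+\mathfrak p_{x_t}$. Euler's formula then gives
$$(\deg f)\,f(\xi_t)=\langle\nabla f(\xi_t),\xi_t\rangle=0 .$$
By continuity $f(\xi)=0$, as claimed.

Taking $f_0=\langle\tau,-\rangle$ gives $\xi\perp\tau$. By the Hilbert–Mumford criterion, there is $\tau_1\in\mathfrak h_0\cap\mathfrak s$ such that the $\mathfrak g_\tau^0$-component of $\xi$ lies in $\mathfrak g^+_{\tau_1}$. The rest of $\xi$ lies in $\mathfrak g_\tau^+$, and $\tau_1$ commutes with $\tau$. So $\tau'=\tau_1+c\tau$ works for $c\gg0$. ∎

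*Proof of Theorem B.* By Lemma 3, $S=\mathrm{Av}_*^{N_\tau}\Phi$ preserves $D_{(H)}(X)$.

Let $E,F\in D_{(H)}(X)$, and let $\xi\in\mathcal V(F)$ and $\eta\in\mathcal V(E)$. By Lemmas 3 and 4, both $\xi$ and $\eta$ are orthogonal to $(\mathfrak h_0\cap\mathfrak s)+\mathbb R\tau$. Moreover $\xi\in\mathfrak g_{\tau'}^+$ for some $\tau'$ in this space. So Theorem A applies and gives
$$\operatorname{Hom}(E,SF)=\operatorname{Hom}(E,\Phi F)\cong\operatorname{Hom}(F,E)^*. \tag{8}$$

Hom spaces are finite-dimensional, so applying (8) twice shows that $S$ is fully faithful. Put $S'=\mathbb DS\mathbb D$. By (8) and Verdier duality, $\operatorname{Hom}(S'F,E)\cong\operatorname{Hom}(E,F)^*$. Hence $\operatorname{Hom}(E,SS'F)\cong\operatorname{Hom}(E,F)$, so $SS'F\cong F$. Thus $S$ is an equivalence, and it is the Serre functor.

Part (a) is the case $\tau=0$.

For (b), take $H=P_\tau$, which has finitely many orbits by the Bruhat decomposition. Let $E,F\in D_{(H)}(X)$ and put $F'=\omega_X^{-1}\otimes\Phi F$. By Lemma 3,
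$$\mathcal V(E)\subset\mathfrak g_\tau^+,\qquad \mathcal V(F')\subset\mathfrak g_\tau^-,\qquad \Phi F'\in D_{(H)}(X).$$
So both $r$ and $b$ are isomorphisms for the pair $(E,F')$, and
$$\operatorname{Hom}(E,\Phi F')\cong\operatorname{Hom}(F',E)^*\cong\operatorname{Hom}(E,F'\otimes\omega_X)=\operatorname{Hom}(E,\Phi F).$$
Comparison with (8) gives $SF\cong\Phi F'$, naturally in $F$. ∎

## 6. Twists and equivariance

From now on $G$ is complex and $P=P_\nu$ is a Borel subgroup. Thus $\omega_X=k_X[2d]$. The group $L=T$ is a maximal torus. It decomposes as $T=T_cA$, with $T_c=T\cap C$ and $A=\exp(\mathfrak t\cap\mathfrak s)$.

### Twists

The space $\widetilde X=G/AN_\nu$ is a $G$-equivariant principal $T_c$-bundle over $X$. A *twist* is a character $\chi:\pi_1(T_c)\to k^\times$. A $\chi$-twisted sheaf on the base of a principal $T_c$-bundle is a sheaf on the total space that is locally constant along the fibres, with scalar monodromy $\chi$. We use the derived category of the abelian category of such sheaves; see [Ka] for the formalism.

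A local section of the bundle identifies twisted sheaves with ordinary ones. Changing the section changes this identification by a rank one local system. So constructibility, microsupport and the six operations are defined, and local statements about them remain valid. Tensor product multiplies twists, and $\mathbb D$ inverts them. For $k=\mathbb C$, the twist corresponding to $\mathcal D_\lambda$-modules is $e^{2\pi i\lambda}$, up to the normalization of $\lambda$.

Consider the $T_c$-bundle $G/A\to G/T=U$. The two maps
$$G/A\to\widetilde X,\qquad gA\mapsto gAN_\nu,\qquad gA\mapsto\sigma(g)AN_\nu$$
cover $p_1$ and $p_2$. Both are $T_c$-equivariant, because $\sigma$ fixes $T_c$ pointwise. They agree over the diagonal, whose preimage is $CA/A$. So they identify $p_1^*\widetilde X$ with $p_2^*\widetilde X$, $G$-equivariantly and by the identity over the diagonal.

Consequently $\Phi$ and $\Psi$ act on $\chi$-twisted complexes. If $E$ and $F$ are both $\chi$-twisted, then $p_1^*F\otimes p_2^*\mathbb DE$ is an *untwisted* complex on $U$. It restricts to $F\otimes\mathbb DE$ on the diagonal and satisfies the microsupport bound of (S1). The proof of Theorem A uses only this complex and this bound, so Theorem A holds for twisted complexes. The criterion for $b$ holds because (S5) is local.

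In the proof of Lemma 2, the sheaf in (7) becomes the extension by zero of a rank one local system on $U_x\cap U_{x'}$. Fact (S6) still applies to it, and the rest of that proof is unchanged.

### Equivariance

We use the equivariant derived categories of [BL]. Forgetful functors are conservative and commute with the six operations. If $H/H'$ is contractible, then $D_H\to D_{H'}$ is fully faithful [BL, 3.7.3], and $D_H(\mathrm{pt})\to D_{H'}(\mathrm{pt})$ is an equivalence. An object $F\in D_H$ is locally constant along $H$-orbits in any local trivialization of the twist, so $\mathcal V(F)\subset\mathfrak h^\perp$.

The map $p_1$ is $H$-equivariant, and $p_2$ is equivariant with respect to the isomorphism $\sigma:H\to\sigma H$. So $\Phi$ defines a functor $D_H\to D_{\sigma H}$ commuting with forgetful functors. It is an equivalence, because the unit and counit of $(\Psi,\Phi)$ become isomorphisms after forgetting equivariance.

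For $E,F\in D_H$, let $\mathcal H(E,F)\in D_H(\mathrm{pt})$ be the direct image of $\mathcal Hom(E,F)$. Then
$$\operatorname{Hom}_H(E,F)=\operatorname{Hom}_H(k,\mathcal H(E,F)).$$
Write $V^\vee$ for the dual of $V\in D_H(\mathrm{pt})$.

If $H\subset C$, the diagonal is $H$-stable in $U$. The constructions of §2 then give morphisms in $D_H(\mathrm{pt})$:
$$\mathcal H(E,\Phi F)\xrightarrow{\ r\ }\mathcal H(F,E)^\vee\xrightarrow{\ b\ }\mathcal H(E,F)[2d]. \tag{9}$$
If $H$ is any $\sigma$-stable algebraic subgroup, then $H/(H\cap C)$ is contractible. So $D_H(\mathrm{pt})\simeq D_{H\cap C}(\mathrm{pt})$, and (9) is defined for $H$ as well.

By conservativity, $r$ in (9) is an isomorphism under the hypothesis of Theorem A. Likewise $b$ is an isomorphism if $\mathcal V(E)\cap\mathcal V(F)\subset\{0\}$. With Lemma 4, this gives the equivariant and twisted form of Theorem B(a).

**Proposition 5.** *If $H$ is $\sigma$-stable and has finitely many orbits on $X$, then*
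$$\mathcal H(E,\Phi F)\cong\mathcal H(F,E)^\vee$$
*in $D_H(\mathrm{pt})$, naturally in $E,F\in D_H$.* ∎

## 7. Proof of Theorem C

We first recall the standard structure of symmetric pairs. Choose $\sigma$ commuting with $\theta$. Let $\mathfrak a_0$ be a maximal abelian subspace of $\{a\in\mathfrak s:\theta a=-a\}$, let $\mathfrak a$ be its complex span, and let $\tau\in\mathfrak a_0$ be regular.

All choices of $Q$ are $K$-conjugate [Vu], so we may take $Q=P_\tau$. Then $K$ and $M=Z_K(\tau)$ are $\sigma$-stable, and
$$\sigma N=N^-,\qquad L_\tau=M\exp\mathfrak a,\qquad \mathfrak k+\mathfrak q=\mathfrak g .$$
The torus $\exp\mathfrak a$ is central in $L_\tau$. The group $K$ has finitely many orbits on $X$ [Ma].

Every $Q$-orbit contains a point fixed by a maximal torus of $L_\tau$, and hence by $\exp\mathfrak a$. So $MN$ and $Q$ have the same orbits. The same holds for $MN^-$ and $\sigma Q$. Consequently, for $F\in D_{MN}$, $F'\in D_{MN^-}$ and $E\in D_K$,
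$$\mathcal V(F)\subset\mathfrak q^\perp=\mathfrak g_\tau^+,\qquad \mathcal V(F')\subset\mathfrak g^-_\tau,\qquad \mathcal V(E)\cap\mathcal V(F)\subset(\mathfrak k+\mathfrak q)^\perp=0. \tag{10}$$

Write $\Upsilon=\mathrm{Av}_*^{N^-}:D_{MN}\to D_{MN^-}$.

**Step 1: $\Upsilon\cong\Phi[-2d]$.** Let $F\in D_{MN}$ and $F'\in D_{MN^-}$. By (10), both maps in (9) are isomorphisms for the group $M$ and the pair $(F',F)$. Hence
$$\operatorname{Hom}_M(F',\Phi F[-2d])\cong\operatorname{Hom}_M(F',F)=\operatorname{Hom}_{MN^-}(F',\Upsilon F).$$
The object $\Phi F$ lies in $D_{MN^-}$, which is a full subcategory of $D_M$. Yoneda's lemma proves the claim.

In particular $\Upsilon$ is an equivalence. Its inverse is its left adjoint $\mathrm{Av}_!^N$.

**Step 2: $\Phi I_!F\cong I_*(F\otimes\varepsilon)[2d+\ell]$ for $F\in D_{MN}$.** The analogous statement, with the inverse of the pseudo-identity functor in place of $\Phi$, is in [GY, §4].

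Put $K_c=K\cap C$ and $M_c=M\cap C$. Restriction $D_K(\mathrm{pt})\to D_M(\mathrm{pt})$ is pullback along $\pi:BM_c\to BK_c$. This is a bundle whose fibre $K_c/M_c$ is a compact manifold of real dimension $\ell$. Its relative orientation sheaf is the determinant character of $M_c$ on $\mathfrak k_c/\mathfrak m_c$, which is $\varepsilon$. Poincaré duality gives
$$\operatorname{Hom}_K(\pi_*W,k)\cong\operatorname{Hom}_M(W,\varepsilon[\ell])\qquad(W\in D_M(\mathrm{pt})). \tag{11}$$

Let $E\in D_K$. For $V\in D_K(\mathrm{pt})$, adjunction gives
$$\begin{aligned}
\operatorname{Hom}_K(V,\mathcal H(I_!F,E))&=\operatorname{Hom}_K(I_!F,V^\vee\otimes E)\\
&=\operatorname{Hom}_M(F,V^\vee\otimes E)=\operatorname{Hom}_M(\pi^*V,\mathcal H(F,E)).
\end{aligned}$$
So $\mathcal H(I_!F,E)\cong\pi_*\mathcal H(F,E)$. We now have isomorphisms, natural in $E$ and $F$:
$$\begin{aligned}
\operatorname{Hom}_K(E,\Phi I_!F)
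&\cong\operatorname{Hom}_K(\mathcal H(I_!F,E),k)&&\text{by Proposition 5}\\
&\cong\operatorname{Hom}_M(\mathcal H(F,E),\varepsilon[\ell])&&\text{by (11)}\\
&\cong\operatorname{Hom}_M(E,F\otimes\varepsilon[2d+\ell])&&\text{by the map $b$ and (10)}\\
&\cong\operatorname{Hom}_K(E,I_*(F\otimes\varepsilon)[2d+\ell]).
\end{aligned}$$
Yoneda's lemma proves the claim.

**Step 3: conclusion.** The functor $\Phi$ is an autoequivalence of both $D_K$ and $D_M$, and it commutes with the forgetful functor between them. It therefore commutes with the left adjoint $I_!$. By Steps 1 and 2,
$$I_!\Upsilon F\cong I_!\Phi F[-2d]\cong\Phi I_!F[-2d]\cong I_*(F\otimes\varepsilon)[\ell].$$
This is the first assertion of Theorem C.

Tensoring with $\varepsilon$ is an involution that commutes with averaging over $N$ and $N^-$. So for $F\in D_{MN}$ and $E\in D_K$,
$$\begin{aligned}
\operatorname{Hom}_K(I_*F,E)
&\cong\operatorname{Hom}_M(\Upsilon F,\;E\otimes\varepsilon[\ell])\\
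&\cong\operatorname{Hom}_{MN^-}\big(\Upsilon F,\;(\mathrm{Av}_*^{N^-}E)\otimes\varepsilon[\ell]\big)\\
&\cong\operatorname{Hom}_{MN}\big(F,\;JE\otimes\varepsilon[\ell]\big).
\end{aligned}$$
The last isomorphism uses $\Upsilon^{-1}=\mathrm{Av}_!^N$. This is the required adjunction. ∎
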